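\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\B}{\mathbf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
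\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}
\title{The Critical Regularity for Elliptic Differential Equations Driven by
Fractional Brownian Motion of Any Hurst Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every non-integer Hurst parameter $H>0$ we identify the critical H\"older
exponent for the equation $\mathrm dX=\sigma(X)\dd B^H$ with uniformly elliptic
$\sigma$. It is $\gamma_H=\max\{\frac1{2H},\frac12,1-\frac1H\}$. If
$\sigma\in\cC^\gamma$ with $\gamma>\gamma_H$, then almost surely the equation
has exactly one solution from every initial datum, and these solutions form a
flow of diffeomorphisms. For every $\gamma<\gamma_H$ this fails in a suitable
dimension. When $H\le1/2$ the driver may be any adapted geometric lift lying in
a finite Wiener chaos, so that $H\le1/4$ is included. This improves the theorem
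of Matsuda and Mayorcas \cite{MM}, which gives pathwise uniqueness for
$H\in(1/3,1)$ and $\gamma>\frac1{2H}\vee\frac{1-H}H$.

\medskip\noindent\textsc{Keywords and phrases.} Fractional Brownian motion,
rough paths, path-by-path uniqueness, stochastic flows, regularisation by noise.

\noindent\textsc{MSC 2020.} 60H10, 60G22, 60L20, 60H50.
\end{abstract}

\tableofcontents

\section{Introduction}

We ask how regular $\sigma\colon\R^{d_1}\to\R^{d_1\times d_2}$ has to be for
\begin{equation}\label{eq:sde}
 \mathrm dX_t=\sigma(X_t)\dd B_t,\qquad X_s=x,\qquad 0\le s\le t\le1,
\end{equation}
to have a unique solution. Here $B$ is a $d_2$-dimensional fractional Brownian
motion (fBm) with Hurst parameter $H\in(0,\infty)\setminus\N$, and $\sigma$ is
\emph{elliptic}, meaning that $\sigma\sigma^\top\ge cI$ for a constant $c>0$.
The equation is an ordinary differential equation for $H>1$, a Young equation
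for $H\in(1/2,1)$ and a rough equation for $H\le1/2$. We show that the critical
H\"older exponent is
\[
 \gamma_H:=\max\Big\{\frac1{2H},\frac12,1-\frac1H\Big\}=
 \begin{cases}1/(2H),&0<H<1,\\ 1/2,&1<H<2,\\ 1-1/H,&H>2.\end{cases}
\]

The deterministic theory \cite{Lyons,Davie} needs $1/H$ derivatives of $\sigma$
when $H<1$, and a Lipschitz coefficient when $H>1$. Matsuda and Perkowski
\cite{MP} went below $1/H$ in the Young case by stochastic sewing. Matsuda and
Mayorcas \cite{MM} then proved pathwise uniqueness for elliptic
$\sigma\in\cC^\gamma$ when
\begin{equation}\label{eq:MM}
 H\in(1/3,1),\qquad \gamma>\frac1{2H}\vee\frac{1-H}H .
\end{equation}
To our knowledge this is the best result in the literature; see also the recent
account in \cite{FT}. Their paper raises several questions. It asks about
$H\le1/3$, and regards $H=1/4$ as a likely barrier. For $H>1$ it expects its
method to give the condition $\gamma>1-\frac1{2H}$. It asks for path-by-path
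uniqueness and for a flow, and it conjectures that $\frac1{2H}$ is optimal in
the Young case. Theorems~\ref{thm:main} and \ref{thm:sharp} answer these
questions.

A parallel literature deals with an irregular drift, for additive noise
\cite{CG,Ger,GG} or for a regular multiplicative coefficient \cite{DG,DGLL}.
Sharp counterexamples for additive noise and time-dependent drift were found by
Hess-Childs and Rowan \cite{HR}.

\subsection{Main Result}

The driver is an \emph{admissible lift} $\B$ of $B$ (Def.~\ref{def:lift}), that
is, an adapted geometric lift in a finite Wiener chaos. The canonical lift is
admissible for $H>1/4$, and the lift of Nualart and Tindel \cite{NT} is
admissible for all $H<1/2$.

If $\gamma\le(1-H)/H$, the classical rough integral in \eqref{eq:sde} is not
available. In the spirit of \cite{Davie,Bai} we therefore define solutions by
their local behaviour. Fix a smooth radial function $\chi$ with values in
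$[0,1]$, equal to $1$ on $\{|\xi|\le1/2\}$ and to $0$ on $\{|\xi|\ge1\}$. Let
$f^\la$ be the function with Fourier transform $\chi(\xi/\la)\hat f(\xi)$, and
let $\Phi^\la_{s,t}$ be the flow of \eqref{eq:sde} with the smooth coefficient
$\sigma^\la$.

\begin{definition}\label{def:sol}
For a given realisation of $\B$, a continuous path $y\colon[s,1]\to\R^{d_1}$
with $y_s=x$ is a \emph{solution} of \eqref{eq:sde} if, for every $r\in(s,1)$,
\[
 \big|y_t-\Phi^{1/(t-r)}_{r,t}(y_r)\big|=o(t-r)\qquad\text{as }t\downarrow r.
\]
\end{definition}

No adaptedness is required. When $\gamma>(1-H)/H$, Lem.~\ref{lem:consistent}
shows that the next theorem also holds with the usual ordinary, Young or rough
notion of solution.

\begin{theorem}[Well-Posedness]\label{thm:main}
Let $H\in(0,\infty)\setminus\N$, let $\B$ be an admissible lift, and let
$\sigma\in\cC^\gamma$ be elliptic with $\gamma>\gamma_H$. There is an adapted
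continuous flow $\Phi$ with the following properties almost surely.
\begin{enumerate}
\item[(i)] For every $\beta\in(1,1+\gamma-\gamma_H)$, each $\Phi_{s,t}$ is a
diffeomorphism of class $\cC^\beta_{\rm loc}$, and
$\Phi^\la_{s,t}(x)-\Phi_{s,t}(x)=O(\la^{-\beta})$ uniformly in $s\le t$ and
locally uniformly in $x$.
\item[(ii)] For all $(s,x)$ simultaneously, $t\mapsto\Phi_{s,t}(x)$ is the only
solution of \eqref{eq:sde}.
\end{enumerate}
In particular, strong existence, pathwise uniqueness and path-by-path
uniqueness hold. Moreover, if $\sigma_n\in C_b^\infty$ are bounded in
$\cC^\gamma$ and converge uniformly to $\sigma$, then their flows converge to
$\Phi$ locally uniformly, in probability.
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $H\in(0,\infty)\setminus\N$ and put $\bar H=H\wedge1$.
\begin{enumerate}
\item[(a)] Let $d_1=d_2=\lfloor2/\bar H\rfloor+3$ and let $\B$ be any admissible
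lift. There is a deterministic elliptic $\sigma$, lying in $\cC^\gamma$ for all
$\gamma<1/(2\bar H)$, for which pathwise uniqueness fails. More precisely, some
filtered probability space carries an fBm of the filtration and two adapted
solutions driven by it, started from $(s,x)=(0,0)$, which differ with probability
at least $1/2$. The coefficient is smooth near both paths at all positive times.
They are classical solutions on $[r,1]$ for every $r>0$, and on $[0,1]$ if
$H>1/2$.
\item[(b)] Let $H>2$, $d_1=d_2=\lceil H\rceil$ and $0<\gamma<1-1/H$. There are a
deterministic elliptic $\sigma\in\cC^\gamma$ and a random point $x$, determined
by $B|_{[0,1/2]}$, such that with probability at least $1/2$ two distinct
classical solutions start from $(1/2,x)$.
\end{enumerate}
Hence, for every $H$, Thm.~\ref{thm:main}(ii) becomes false if $\gamma_H$ is
replaced by a smaller number.
\end{theorem}

The theorems are proved in Sec.~\ref{sec:flow} and Sec.~\ref{sec:counter}
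respectively.

\begin{remark}[Comparison with \eqref{eq:MM}]
For $H<1/2$ we have $\gamma_H<(1-H)/H$, and $\gamma_H$ is half the exponent of
the deterministic theory. For $H>1$ we have $\gamma_H<1-\frac1{2H}$. For
$H\in(1/2,1)$, Thm.~\ref{thm:sharp}(a) confirms the non-uniqueness conjecture
of \cite{MM}.
\end{remark}

\begin{remark}[Limitations]
We do not treat the borderline $\gamma=\gamma_H$, and the dimensions in
Thm.~\ref{thm:sharp} are not claimed to be minimal. For $H<2$, $\gamma_H$ is
critical both for Thm.~\ref{thm:main}(ii) and for pathwise uniqueness from a
fixed point. For $H>2$, example (b) uses a random initial point, so uniqueness
from a fixed deterministic point is not decided when $1/2\le\gamma\le1-1/H$.
For $H\le1/2$ the flow depends on the choice of lift, as it does for smooth
$\sigma$.
\end{remark}

\subsection{Overview of the Proof}

We differentiate $\Phi^\la$ in $\la$. With $X_t=\Phi^\la_{s,t}(x)$ and
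$J_t=\nabla\Phi^\la_{s,t}(x)$,
\begin{equation}\label{eq:duhamel}
 \la\partial_\la X_t=J_t\int_s^tJ_r^{-1}\,(\la\partial_\la\sigma^\la)(X_r)\dd B_r .
\end{equation}
The function $\la\partial_\la\sigma^\la$ has size $\la^{-\gamma}$ and frequency
$\la$. The key estimate, Prop.~\ref{prop:key}, says that \eqref{eq:duhamel} is
of order about $\la^{-1-(\gamma-\gamma_H)}$ as long as $J$ is close to the
identity. As in a Nash--Moser scheme, interpolation with a crude bound on high
derivatives then shows that $J$ does stay close to the identity. Uniqueness
follows from the Lipschitz flow by the argument of Shaposhnikov \cite{Sha}.

\subsubsection*{Rough and Young case: $H<1$}
The integral is a sum of about $\la^{1/H}$ terms of size $\la^{-1-\gamma}$, and
we prove square-root cancellation. As in \cite{Ger,MP,MM}, we condition on a
slightly earlier time and use local nondeterminism. The lifts available for
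$H\le1/4$ are not local functions of the path \cite{CF}, so we avoid explicit
computations with them. We approximate each term by Gaussian polynomials and
integrate by parts, using only hypercontractivity.

\subsubsection*{Smooth case: $H>1$}
Cancellation between time blocks of length $\la^{-1/H}$ leads only to
$\gamma>1-\frac1{2H}$. There is further cancellation inside most blocks,
because the path crosses the oscillations of $\sigma$ transversally. We capture
it by a velocity averaging estimate, an idea from kinetic theory
\cite{GLPS,CJ}.

\subsubsection*{Non-uniqueness}
As in \cite{HR}, a random coefficient amplifies a small separation through a
cascade of scales. Our coefficient is autonomous, and some components of the
noise serve as a clock. The amplification is bounded below by the cutset
argument of Nash-Williams \cite{NW}, which needs only the chain rule and so
works for every lift. Example (b) is of Peano type, like the counterexamples in
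\cite{GG}.

\subsection{Notation}
\begin{itemize}
\item $\bar H=H\wedge1$. For $\gamma\notin\N$, $\cC^\gamma$ is the space of
functions with bounded derivatives of orders $0,\dots,\lfloor\gamma\rfloor$, the
last being H\"older of order $\gamma-\lfloor\gamma\rfloor$. An unmarked norm
$\|\cdot\|$ is the supremum norm in space, and $\|\cdot\|_p$ is the norm of
$L^p(\Omega)$.
\item Constants in $\lesssim$ and $O(\cdot)$ are deterministic. They never
depend on times, points, or the frequencies $\la,\mu,\nu,\Lambda$. Given a small
parameter $\ka$, we write $a\preceq b$ if $a\lesssim\la^{C\ka}b$ with $C$
depending only on $H$ and $\gamma$. We write $O(\la^{-\infty})$ for a quantity
that is $O(\la^{-M})$ for every $M$.
\item A dot denotes $\la\partial_\la$. Time derivatives are written
$\partial_t$.
\item A function $g$ on $\R^{d_1}$ is \emph{annular} if $\|g\|\lesssim1$ and
$\hat g$ is supported in $\{1/4\le|\xi|\le2\}$. By Bernstein's inequalities its
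derivatives are annular, and $g=\operatorname{div}G$ with
$G=\nabla\Delta^{-1}g$ annular.
\end{itemize}

\section{Preliminaries}

\subsection{Fractional Brownian Motion and Its Lifts}

Let $(\cF_t)$ be the completed filtration of $B$. For $H<1$, $B$ is a Volterra
transform of a Brownian motion $W$ with the same filtration. Local
nondeterminism (see \cite[Sec.~2.5]{MM}) states that
\begin{equation}\label{eq:lnd}
 B_t-\E[B_t\mid\cF_r]=\varrho_{r,t}\,\xi,\qquad \varrho_{r,t}\gtrsim(t-r)^H,
\end{equation}
where $\varrho_{r,t}$ is deterministic and $\xi$ is a standard Gaussian vector in
the first chaos of the increments of $W$ after time $r$.

For $H>1$ one defines $B^H_t=\int_0^tB^{H-1}_r\dd r$, as in \cite{Ger}. We then
write $v=\partial_tB$, and $W$ is the Brownian motion behind
$B^{H-\lfloor H\rfloor}$. Let $\mathcal H$ be the Cameron--Martin space of a
component of $v$. For $\psi\in C_c^\infty(0,\infty)$, $r\ge0$ and $u>0$,
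\begin{equation}\label{eq:cm}
 \|\psi((\cdot-r)/u)\|_{\mathcal H}\lesssim_\psi u^{1-H}.
\end{equation}
Indeed, the Cameron--Martin norm of two-sided fBm of parameter $H_0<1$ is a
multiple of the homogeneous Sobolev norm of order $H_0+1/2$, and we apply this
to the derivative of order $\lfloor H\rfloor-1$. The function in \eqref{eq:cm}
vanishes on $[0,r]$, so it has the same Cameron--Martin norm for the conditional
law of $v$ given $\cF_r$.

We write $\B^w_{s,t}$ for the component of a rough path indexed by the word $w$,
and $\|\B\|_{\alpha;I}$ for its homogeneous $\alpha$-H\"older norm on $I$. The
exponent $\alpha<\bar H$ is always taken so that
$\lfloor1/\alpha\rfloor=\lfloor1/\bar H\rfloor$.

\begin{definition}\label{def:lift}
A random weakly geometric rough path $\B$ over $B$ is \emph{admissible} if
$\|\B\|_{\alpha;[0,1]}$ has all moments for every $\alpha<\bar H$, and if the
variables $\B^w_{s,t}$, $|w|\le\lfloor1/\bar H\rfloor$, are $\cF_t$-measurable
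and lie in a fixed finite sum of Wiener chaoses of $W$.
\end{definition}

For $H>1/2$ the path itself is the only lift. For $H\in(1/4,1/2]$ the canonical
lift \cite{CQ} is admissible. So is, for every $H<1/2$, the lift of
\cite[Thm.~1.1]{NT}, whose components are multiple Stratonovich integrals of
deterministic kernels over subsets of $[0,t]^{|w|}$. In both cases the moment
condition follows from the $L^2$ bounds in those papers, hypercontractivity and
Kolmogorov's criterion.

By Lyons' extension theorem, $\B^w_{s,t}$ is defined for all words, as a limit of
polynomials of bounded degree in the lower levels. It is therefore
$\cF_t$-measurable, has chaos order bounded in terms of $|w|$, and satisfies
$|\B^w_{s,t}|\lesssim(\|\B\|_{\alpha;[s,t]}(t-s)^\alpha)^{|w|}$. Comparison with
a larger H\"older exponent gives
\begin{equation}\label{eq:good}
 \PP\big(\|\B\|_{\alpha;I}>1\text{ for some interval $I$ of length at most }u\big)
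 \lesssim_M u^M\qquad\text{for all }M.
\end{equation}

\subsection{Euler Expansions and Solutions}

Regard the columns of $V\in C_b^\infty$ as first order operators, and put
$V_w=V_{i_1}\cdots V_{i_k}\mathrm{id}$ for $w=i_1\dots i_k$, with
$V_\emptyset=\mathrm{id}$. Let $\phi$ be the flow of $V$ driven by a weakly
geometric rough path $\mathbf x$, and suppose that
$\varepsilon:=\|\mathbf x\|_{\alpha;[s,t]}(t-s)^\alpha\le1$. We use two standard
facts. First, if $\gamma\notin\N$ and $(1+\gamma)\alpha>1$, then
\begin{equation}\label{eq:euler0}
 \Big\|\phi_{s,t}-\sum_{|w|<1+\gamma}V_w\mathbf x^w_{s,t}\Big\|\le C\varepsilon^{1+\gamma},
\end{equation}
where $C$ depends on $V$ only through $\|V\|_{\cC^\gamma}$
\cite[Cor.~10.15]{FV}. Second, $\phi_{s,t}$ is a smooth diffeomorphism, and for
$k\ge1$ the norm $\|\nabla^k\phi_{s,t}\|$ is bounded in terms of finitely many
$C^j$ norms of $V$ \cite[Prop.~11.11]{FV}. Interpolating between these facts,
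with $\gamma$ large, we get for all $k,L\ge0$
\begin{equation}\label{eq:euler}
 \Big\|\nabla^k\Big(\phi_{s,t}-\sum_{|w|\le L}V_w\mathbf x^w_{s,t}\Big)\Big\|
 \le C\varepsilon^{L+1},
\end{equation}
with $C$ depending on $\alpha,k,L$ and finitely many $C^j$ norms of $V$.

When $\sigma\in\cC^\gamma$ with $\gamma>1/\bar H-1$, a \emph{classical solution}
is a path satisfying Davie's estimate
\[
 \Big|y_t-\sum_{|w|\le\lfloor1/\bar H\rfloor}\sigma_w(y_r)\B^w_{r,t}\Big|
 \le C(t-r)^\theta\qquad\text{for some }\theta>1 .
\]
By the sewing lemma this is the usual ordinary, Young or rough notion, which is
the one used in \cite{MM}.

\begin{lemma}\label{lem:consistent}
(a) Let $\gamma>1/\bar H-1$. Every classical solution satisfies
Def.~\ref{def:sol}, and every uniform limit of $\Phi^\la_{s,\cdot}(x)$ as
$\la\to\infty$ is a classical solution.

(b) Let $\sigma$ be bounded and smooth near $y_r$, and let $y$ solve the
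equation classically on some interval $[r,r']$. Then the condition of
Def.~\ref{def:sol} holds at $r$.
\end{lemma}

\begin{proof}
(a) Decrease $\gamma$ so that $\gamma<\lfloor1/\bar H\rfloor$, and choose
$\alpha$ with $\theta=(1+\gamma)\alpha>1$. Then \eqref{eq:euler0} holds for
$\Phi^\la$ uniformly in $\la$. Also
$\|(\sigma^\la)_w-\sigma_w\|\lesssim\la^{|w|-1-\gamma}$ for $1\le|w|<1+\gamma$.
Taking $\la=1/(t-r)$ gives the first claim, because
$1+\gamma-|w|+\alpha|w|\ge\theta$. Letting $\la\to\infty$ gives the second.

(b) Near $y_r$ we have $\sigma^\la-\sigma=O(\la^{-\infty})$ in every $C^k$ norm,
and solutions depend on smooth vector fields in a locally Lipschitz way.
\end{proof}

\subsection{The Smoothed Flows}\label{sec:setup}

From here to the end of Sec.~\ref{sec:flow} we assume the hypotheses of
Thm.~\ref{thm:main}. We may suppose that $\gamma\notin\N$. Put
$\delta=\gamma-\gamma_H$ and fix a non-integer $\beta\in(1,1+\delta)$. We choose,
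in this order, a small $\ka>0$, a small $\eta>0$ and a large integer $\Lambda$.
Set
\[
 \alpha=\frac{\bar H}{1+\ka},\qquad h(\la)=\la^{-(1+\ka)/\alpha},\qquad
 L=\lceil2\gamma/\ka\rceil,\qquad \tau=h(\Lambda),\qquad R=\tau^{-2}.
\]
Thus $\la h(\la)^\alpha=\la^{-\ka}$. To localise in space, let
\[
 V^\la=\zeta\sigma^\la+(1-\zeta)\sigma^{\la_*},\qquad \zeta=\chi(\cdot/2R).
\]
Here $\la_*$ is a constant so large that the $V^\la$, $\la\ge\la_*$, are
elliptic with a common constant. Let $\phi^\la$ be the flow of $V^\la$, and let
$\cE^\la_{s,t}=\sum_{|w|\le L}V^\la_w\B^w_{s,t}$. For $\la\ge1$ we have
$\|\nabla^kV^\la\|\lesssim\la^{(k-\gamma)_+}$ and
$\|\nabla^k\dot V^\la\|\lesssim\la^{k-\gamma}$. Since $\gamma>1/2$, it follows
for non-empty $w$ that
\begin{equation}\label{eq:Vw}
 \|\nabla^k\dot V^\la_w\|\lesssim\la^{k+|w|-1-\gamma},\qquad
 \|\nabla^kV^\la_w\|\lesssim\la^{k+|w|-3/2}\quad\text{if }k+|w|\ge2 .
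\end{equation}

Let $\cG$ be the event that $\|\B\|_{\alpha;I}\le1$ for all intervals $I$ of
length at most $\tau$ and, if $H>1$, that $\sup_{[0,1]}|v|\le\Lambda^\ka$. Then
$\PP(\cG)\to1$ as $\Lambda\to\infty$. If $H>1$, then on $\cG$ we have
$\int_s^t|v|\le(t-s)^\alpha$ whenever $t-s\le\tau$.

\begin{lemma}\label{lem:short}
Let $\la\ge1$, $t-s\le h(\la)$ and $\|\B\|_{\alpha;[s,t]}\le1$. For $k\ge0$,
\begin{gather}
 \|\nabla^k(\phi^\la_{s,t}-\cE^\la_{s,t})\|+
 \|\nabla^k(\dot\phi^\la_{s,t}-\dot\cE^\la_{s,t})\|
 \lesssim\la^{k-2\gamma}(t-s)^\alpha,\label{eq:short1}\\
 \|\nabla^k\dot\phi^\la_{s,t}\|\lesssim\la^{k-\gamma}(t-s)^\alpha,\qquad
 \|\nabla^k(\nabla\phi^\la_{s,t}-I)\|\lesssim\la^{k+1/2}(t-s)^\alpha.\label{eq:short2}
\end{gather}
If $H>1$, $t-s\le\tau$ and $\cG$ holds, then \eqref{eq:short2} also bounds the
total variation on $[s,t]$ of the same quantities as functions of the terminal
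time.
\end{lemma}

\begin{proof}
The fields $(x,\theta)\mapsto V^{\la\exp(\sin\theta)}(x/\la)$ are bounded in every
$C^j$, uniformly in $\la$. Treat $\theta$ as an additional coordinate that does
not move, and apply \eqref{eq:euler} to the dilation of $\B$ by $\la$. At
$\theta=0$ this bounds the left side of \eqref{eq:short1} by a multiple of
$\la^{k-1}(\la(t-s)^\alpha)^{L+1}\le\la^{k-\ka L}(t-s)^\alpha$. Together with
\eqref{eq:Vw} it gives \eqref{eq:short2}. For the last claim, differentiate
$\partial_t\phi^\la=V^\la(\phi^\la)v$ in $x$ and $\la$, insert \eqref{eq:short2},
and integrate in time.
\end{proof}

\begin{lemma}\label{lem:annular}
For $1\le|w|\le L$ there is an annular $g_w$, depending on $\la$, such that
\[
 \dot V^\la_w(x)=\la^{|w|-1-\gamma}\big(g_w(\la x)+O(\la^{-\gamma})\big).
\]
\end{lemma}

\begin{proof}
Each component of $\la^{1+\gamma-|w|}\dot V_w^\la$ is a finite sum of products
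$fg$ of the following kind. The factor $g$ is an entry of
$\la^{\gamma-|k|}\partial^k\dot\sigma^\la$, so it is bounded and has spectrum in
$\{\la/2\le|\xi|\le\la\}$. The factor $f$ is a product of entries of
$\la^{-|k|}\partial^kV^\la$ and $\la^{-|k|}\partial^k\zeta$, so it is bounded in
$\cC^\gamma$. Hence $f=f^{\la/4}+O(\la^{-\gamma})$, and $f^{\la/4}g$ has spectrum
in $\{\la/4\le|\xi|\le2\la\}$.
\end{proof}

For a path on $[s,(s+\tau)\wedge1]$, let $\|\cdot\|_\cV$ be the supremum norm if
$H<1$, and the supremum norm plus the $(2-\ka)$-variation if $H>1$. We view
$x\mapsto\dot\phi^\nu_{s,\cdot}(x)$ as a $\cV$-valued function and define
\[
 \cN(\nu)=\sup_s\Big(\nu^\beta\|\dot\phi^\nu_{s,\cdot}\|_{L^\infty(\cV)}
 +\|\dot\phi^\nu_{s,\cdot}\|_{\cC^\beta(\cV)}\Big),\qquad
 \cA_\la=\cG\cap\Big\{\int_1^\la\cN(\nu)\frac{\mathrm d\nu}\nu\le\eta\Big\}.
\]
On $\cG$, Lem.~\ref{lem:short} and the chain rule show that $\cN$ is locally
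bounded, and that $\cN(\nu)\lesssim\nu^{\beta-\gamma}/\Lambda$ for
$\nu\le\Lambda$. Since $\beta-\gamma<1/2$, for large $\Lambda$ we have
\begin{equation}\label{eq:start}
 \int_1^\Lambda\cN(\nu)\frac{\mathrm d\nu}\nu\le\frac\eta3\qquad\text{on }\cG .
\end{equation}
On $\cG$ the map $\phi^1_{s,\cdot}$ and its gradient are within $O(1/\Lambda)$ of
the identity in $\cV$. So on $\cA_\la$, for $1\le\mu\le\nu\le\la$ and all $s,x$,
\begin{equation}\label{eq:boot}
 \|\phi^\nu_{s,\cdot}(x)-x\|_\cV\le1,\qquad
 \|\nabla\phi^\nu_{s,\cdot}(x)-I\|_\cV\le2\eta,\qquad
 \|\phi^\nu_{s,\cdot}(x)-\phi^\mu_{s,\cdot}(x)\|_\cV\le\mu^{-\beta}.
\end{equation}
The next two sections prove the key estimate.

\begin{proposition}\label{prop:key}
For every $p\in[2,\infty)$, uniformly in $\la\ge\Lambda$, $s$ and $x$,
\[
 \big\|\one_{\cA_\la}\|\dot\phi^\la_{s,\cdot}(x)\|_\cV\big\|_p\preceq\la^{-1-\delta}.
\]
\end{proposition}

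\section{Rough and Young Case: $H\in(0,1)$}

In this section we put
\[
 h=h(\la),\qquad \ell=\la^{-(1-\ka)/H},\qquad n=\lceil\ell/h\rceil,
\]
and define $\mu\le\la$ by $h(\mu)=(n+1)h$. Then $n\preceq1$, $\la\preceq\mu$ and
$1/h\preceq\la^{1/H}$.

\subsection{Polynomial Approximation and Oscillation}

\begin{lemma}\label{lem:poly}
If $t-r\le(n+1)h$ and $\|\B\|_{\alpha;[r,t]}\le1$, then
\[
 \la\|\phi^\la_{r,t}-\cE^\mu_{r,t}\|+\|\nabla\phi^\la_{r,t}-\nabla\cE^\mu_{r,t}\|
 \preceq\la^{-\gamma},\qquad \|\nabla\cE^\mu_{r,t}-I\|\lesssim\mu^{-1/2}.
\]
\end{lemma}

\begin{proof}
Split $[r,t]$ into at most $n+1$ steps $[t_j,t_{j+1}]$ of length at most $h$, and
let $\nu\in[\mu,\la]$. By \eqref{eq:short2}, on each step
$\|\nabla\phi^\nu-I\|\lesssim\la^{-1/2}$, $\|\nabla^2\phi^\nu\|\lesssim\la^{1/2}$
and $\|\nabla^k\dot\phi^\nu\|\lesssim\la^{k-1}\nu^{-\gamma}$. As $n\le\la^{1/2}$,
every composition of consecutive steps has gradient $O(1)$ and Hessian $O(\la)$.
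The chain rule
\begin{equation}\label{eq:chain}
 \dot\phi^\nu_{r,t}=\sum_j\big(\nabla\phi^\nu_{t_{j+1},t}\circ\phi^\nu_{r,t_{j+1}}\big)
 \big(\dot\phi^\nu_{t_j,t_{j+1}}\circ\phi^\nu_{r,t_j}\big)
\end{equation}
therefore gives $\|\nabla^k\dot\phi^\nu_{r,t}\|\lesssim n\la^{k-1}\nu^{-\gamma}$
for $k=0,1$. Integrate this against $\mathrm d\nu/\nu$ over $[\mu,\la]$, and use
\eqref{eq:short1} at frequency $\mu$. This proves the first bound. The second
follows from \eqref{eq:Vw}.
\end{proof}

\begin{lemma}\label{lem:osc}
On a Gaussian space, let $\xi$ be a standard Gaussian vector of $\R^{d_2}$ in the
first chaos. Let $Q\in\R$ and $P\in\R^{d_1}$ have chaos order at most $q$. Let $a$
be a deterministic matrix with $aa^\top\ge A^2I$. For annular $g$,
$y\in\R^{d_1}$ and $M\in\N$,
\[
 |\E[Q\,g(y+a\xi+P)]|\lesssim_{q,M}\|Q\|_2\Big(\frac{1+\|P\|_2}A\Big)^M .
\]
\end{lemma}

\begin{proof}
Both $P$ and $Q$ are polynomials in $\xi$ whose coefficients are independent of
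$\xi$. Let $e_i$ be the $i$th column of $a^\top(aa^\top)^{-1}$, so that
$|e_i|\le1/A$. Let $D_i=e_i\cdot\nabla_\xi$, with adjoint $D_i^*=e_i\cdot\xi-D_i$.
Put $Y=y+a\xi+P$, so that $D_iY^j=\delta_{ij}+D_iP^j$. Writing
$g=\operatorname{div}G$ and integrating by parts, we find
\[
 \E[Qg(Y)]=\sum_i\E\big[(D_i^*Q)\,G_i(Y)\big]
 -\sum_{i,j}\E\big[Q\,(D_iP^j)\,\partial_jG_i(Y)\big].
\]
The functions $G_i$ and $\partial_jG_i$ are annular. Their prefactors have bounded
chaos order, and by hypercontractivity their $L^2$ norms are
$\lesssim\|Q\|_2(1+\|P\|_2)/A$. Repeat this $M$ times.
\end{proof}

\subsection{The Key Estimate}

\begin{proof}[Proof of Prop.~\ref{prop:key} for $H<1$]
Let $t_j=s+jh$ range over $[s,(s+\tau)\wedge1]$. Put $X_j=\phi^\la_{s,t_j}(x)$ and
$J_j=\nabla\phi^\la_{s,t_j}(x)$.

\step1 We reduce to a sum of bounded adapted terms. Let $j'=(j-n)_+$, let $G_j$
be the event $\{\|\B\|_{\alpha;[t_{j'},t_{j+1}]}\le1\}$, and for $1\le|w|\le L$
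put
\[
 Z^w_j=\one_{G_j}\one_{\{|J_{j'}^{-1}|\le2\}}\,J_{j+1}^{-1}\,g_w(\la X_j)\,
 \la^{|w|}\B^w_{t_j,t_{j+1}} .
\]
This variable is $\cF_{t_{j+1}}$-measurable, and it is $O(1)$ by
Lem.~\ref{lem:poly}. On $\cA_\la$ both indicators equal $1$. By
\eqref{eq:chain}, \eqref{eq:short1} and Lem.~\ref{lem:annular}, on that event
\begin{equation}\label{eq:sum}
 \dot\phi^\la_{s,t_N}(x)=\la^{-1-\gamma}J_N\sum_{j<N}
 \Big(\sum_{1\le|w|\le L}Z^w_j+O(\la^{-\gamma})\Big).
\end{equation}

\step2 We show that, for $j\ge n$ and $r=t_{j-n}$,
\begin{equation}\label{eq:mean}
 \|\E[Z_j^w\mid\cF_r]\|_p\preceq\la^{-\gamma}.
\end{equation}
Define
\[
 Q=\one_{\{|J_{j'}^{-1}|\le2\}}J_{j'}^{-1}\sum_{k=0}^{\lceil2\gamma\rceil}
 \big(I-\nabla\cE^\mu_{r,t_{j+1}}(X_{j'})\big)^k\la^{|w|}\B^w_{t_j,t_{j+1}},
 \qquad Y=\la\,\cE^\mu_{r,t_j}(X_{j'}).
\]
By \eqref{eq:Vw}, every moment of $Q$ is $O(1)$. On $G_j$, Lem.~\ref{lem:poly} and
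the Neumann series give $|Z_j^w-Qg_w(Y)|\preceq\la^{-\gamma}$. By
\eqref{eq:good}, $\PP(G_j^c)=O(\la^{-\infty})$. Hence
$\|Z_j^w-Qg_w(Y)\|_p\preceq\la^{-\gamma}$.

By \eqref{eq:lnd} we can write $Y=y+a\xi+P$, where $y$ is $\cF_r$-measurable and
\[
 a=\la\varrho_{r,t_j}V^\mu(X_{j'}),\qquad
 P=\la\sum_{2\le|w'|\le L}V^\mu_{w'}(X_{j'})\B^{w'}_{r,t_j}.
\]
Since $t_j-r\ge\ell$, ellipticity gives $aa^\top\gtrsim\la^{2\ka}I$. By
\eqref{eq:Vw}, every $L^p$ norm of $P$ is $\lesssim\la\mu^{-3/2}\lesssim1$.
Conditionally on $\cF_r$, the variables $P$ and $Q$ have bounded chaos order in
the increments of $W$ after $r$. We apply Lem.~\ref{lem:osc} conditionally, and
then the inequalities of H\"older and Jensen. This gives
$\|\E[Qg_w(Y)\mid\cF_r]\|_p=O(\la^{-\infty})$ and proves \eqref{eq:mean}.

\step3 Along each residue class of $j\ge n$ modulo $n+1$, the variables
$Z^w_j-\E[Z_j^w\mid\cF_{t_{j-n}}]$ are bounded martingale differences.
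Burkholder's inequality and \eqref{eq:mean} give
\[
 \Big\|\sum_{j<N}Z^w_j\Big\|_p\preceq n+\sqrt{nN}+N\la^{-\gamma}\preceq\la^{1/(2H)},
\]
because $N\preceq\la^{1/H}$ and $\gamma>1/(2H)$. By \eqref{eq:sum},
$\|\one_{\cA_\la}\dot\phi^\la_{s,t_N}(x)\|_p\preceq\la^{-1-\delta}$. Taking the
maximum over $N$ costs a factor $h^{-1/p}$, which is $\preceq1$ because we may
assume $p\ge1/\ka$. Times between grid points add $O(\la^{-1-\gamma})$, by
\eqref{eq:short2} and the chain rule.
\end{proof}

\section{Smooth Case: $H>1$}

In this section we put
\[
 \ell=\la^{-(1-\ka)/H},\qquad \mu=\la^{1-\ka},\qquad V=V^\mu,\qquad
 \vartheta=1-\gamma_H=\tfrac12\wedge\tfrac1H .
\]
We fix a scalar annular function $g$ and an index $i\le d_2$. Since
$\gamma\wedge1>1-1/H$, for small $\ka$ we have
\begin{equation}\label{eq:block}
 \la^\ka\ell\,\|\nabla^nV\|\lesssim\la^{-\ka}\mu^{n-1},\qquad n\ge1 .
\end{equation}

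\subsection{Velocity Averaging}

The two lemmas here are deterministic. In them, $v$ is any continuous path with
$|v|\le2\la^\ka$.

\begin{lemma}\label{lem:phase}
On an interval of length $\theta\le2\ell$, let $k$ be continuous with
$0\le k\le1$ and $\int k\gtrsim\theta$. Let $X(z)$ be the terminal value of the
solution of $\partial_tX=V(X)(v+kz)$ started from $x$. Suppose that
$\la\theta\varrho\ge\la^\ka$, and that $\Psi$ is supported in
$\{z\in\R^{d_2}:|z|\le2\}$ with $\|\nabla^n\Psi\|_{L^1}\lesssim_n\varrho^{-n}$ for
all $n\ge0$. Then
\[
 \int\Psi(z)\,g(\la X(z))\dd z=O(\la^{-\infty}).
\]
\end{lemma}

\begin{proof}
Differentiate the equation in $z$. Gronwall's lemma, \eqref{eq:block} and
induction on $n$ give
\[
 \nabla_zX=V(x)\textstyle\int k+O(\la^{-\ka}\theta),\qquad
 |\nabla^n_zX|\lesssim\mu^{n-1}\theta^n\quad(n\ge1).
\]
By ellipticity $\nabla_zX$ has a right inverse whose columns $e_j$ satisfy
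$|\nabla_z^ne_j|\lesssim\theta^{-1}(\mu\theta)^n$. With $g=\operatorname{div}G$ we
have $g(\la X)=\la^{-1}\sum_je_j\cdot\nabla_z[G_j(\la X)]$. Each integration by
parts thus gains a factor $(\la\theta)^{-1}(\mu\theta+1/\varrho)\le2\la^{-\ka}$.
\end{proof}

\begin{lemma}\label{lem:average}
Let $[t_0,t_1]$ have length at most $\ell$, and let $u\ge\ell$, $\varrho\le1$ and
$x_0\in\R^{d_1}$. Let $X_{t,t'}(x,z)$ be the flow of the field $b=V(x)(v_t+z)$.
Let $S(x,z)$ be the $2$-variation on $[t_0,t_1]$ of
\[
 I_t=\int_{t_0}^tg(\la X_{t_0,r}(x,z))\,(v_r+z)^i\dd r .
\]
For any constant $C_0\ge1$, the mean of $S^2$ over
$\{|x-x_0|\le C_0u\varrho,\ |z|\le\varrho\}$ is $\preceq\ell/(\la\varrho)$.
\end{lemma}

\begin{proof}
Fix $t''\in[t_0,t_1]$ and put
$f(t,x,z)=\int_t^{t''}g(\la X_{t,r}(x,z))(v_r+z)^i\dd r$. Then
\[
 (\partial_t+b\cdot\nabla_x)f=-g(\la x)(v_t+z)^i,\qquad f(t'',\cdot,\cdot)=0.
\]
With $\bar X_t=X_{t_0,t}(x_0,0)$, introduce the weights
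\[
 \pi(t,x)=(u\varrho)^{-d_1}\Big(1+\frac{|x-\bar X_t|^2}{(u\varrho)^2}\Big)^{-d_1},
 \qquad \pi'(z)=\varrho^{-d_2}\chi(z/2\varrho).
\]
For $|z|\le2\varrho$, \eqref{eq:block} gives
$|\partial_t\pi+\operatorname{div}_x(b\pi)|\lesssim(\la^\ka\|\nabla V\|+1/u)\pi
\lesssim\pi/\ell$. So $e(t)=\iint\pi\pi'f^2\dd x\dd z$ satisfies
\[
 |\partial_te|\lesssim\frac e\ell+\sup_x\int_t^{t''}\Big|\int\pi'(z)(v_t+z)^i(v_r+z)^i
 g(\la X_{t,r}(x,z))\dd z\Big|\dd r .
\]
The inner integral is always $O(\la^{2\ka})$. By Lem.~\ref{lem:phase} with $k=1$,
it is $O(\la^{-\infty})$ once $r-t\ge\la^\ka/(\la\varrho)$. Gronwall's lemma gives
$e(t')\preceq(t''-t')/(\la\varrho)$ for $t_0\le t'\le t''$.

The map $X_{t_0,t'}(\cdot,z)$ has gradient close to $I$, and it sends our ball into
a ball of radius $O(u\varrho)$ about $\bar X_{t'}$. Hence the mean of
$|I_{t''}-I_{t'}|^2$ is $\preceq(t''-t')/(\la\varrho)$. Trivially it is also
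$\preceq(t''-t')^2$.

Let $I_D$ denote the increment of $I$ over $D$, and let $\mathcal D_n$ be the
$n$th dyadic partition of $[t_0,t_1]$. Up to endpoints, every subinterval is a
union of dyadic intervals with at most two from each generation. Therefore
$S\le\sqrt2\sum_{n\ge0}(\sum_{D\in\mathcal D_n}|I_D|^2)^{1/2}$. The mean square of
the $n$th term is $\preceq\min\{\ell/(\la\varrho),2^{-n}\ell^2\}$. Summing over
$n$ costs a factor $O(\log\la)$.
\end{proof}

\subsection{The Key Estimate}

\begin{proof}[Proof of Prop.~\ref{prop:key} for $H>1$]
Let $X_t=\phi^\mu_{s,t}(x)$ and $I_t=\int_s^tg(\la X_r)v_r^i\dd r$.

\step1 It suffices to prove, for every annular $g$ and every $i$, that
\begin{equation}\label{eq:var}
 \big\|\one_{\cA_\la}\|I\|_{(2+\ka)\text{-var}}\big\|_p\preceq\la^{-\vartheta}.
\end{equation}
Indeed, on $\cG$ the total variation of $I$ is $O(1)$. By interpolation
\eqref{eq:var} then holds for the $(2-\ka)$-variation as well. Put
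$y=\la(\phi^\la_{s,\cdot}(x)-X)$ and $J=\nabla\phi^\la_{s,\cdot}(x)$. On
$\cA_\la$, \eqref{eq:boot} gives $\|y\|_\cV\le\la\mu^{-\beta}\le\la^{-\ka}$ and
$\|J\|_\cV+\|J^{-1}\|_\cV\lesssim1$. By \eqref{eq:duhamel} for $V^\la$ and
Lem.~\ref{lem:annular},
\[
 \dot\phi^\la_{s,t}(x)=\la^{-\gamma}J_t\sum_i\int_s^tJ_r^{-1}
 \big(g_i(\la X_r+y_r)+O(\la^{-\gamma})\big)v^i_r\dd r .
\]
Expand $g_i$ in $y_r$ to order $\lceil1/\ka\rceil$. The error terms contribute
total variation $O(\la^{-1/2})$ to the integrals. Each remaining term is the
integral of $J^{-1}$ times a monomial in $y$ against a path of the form $I$.
Young's inequality applies because $2-\ka<2$. It gives the bound
$\la^{-\gamma-\vartheta}=\la^{-1-\delta}$ of the proposition.

\step2 We bound a sum of squares. Cut the time interval into blocks at the points
$t_j=s+j\ell$, the last block possibly being shorter. Let $S_j$ be the
$2$-variation of $I$ on $[t_j,t_{j+1}]$. Let $\cB_j\in\cF_{t_{j+1}}$ be the event
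\[
 \sup_{[s,t_{j+1}]}|v|\le\la^\ka,\qquad\int_s^{t_{j+1}}|v|\le\frac1\Lambda,\qquad
 \|\nabla\phi^\mu_{r,r'}-I\|\le2\eta\quad\text{for }s\le r\le r'\le t_{j+1}.
\]
These events decrease in $j$ and contain $\cA_\la$. Put $a_j=\one_{\cB_j}S_j^2$, so
that $a_j\preceq\ell^2$. We claim that
\begin{equation}\label{eq:aj}
 \E[a_j\mid\cF_r]\preceq\frac{\ell}{\la u^{H-1}}\qquad\text{if }r\ge s\text{ and }
 u:=t_j-r\ge\ell .
\end{equation}

Put $\varrho=u^{H-1}$. Take $\psi_1\in C_c^\infty(0,1)$ non-negative with integral
$1$, and $\psi_2\in C^\infty_c(0,3)$ with values in $[0,1]$ and equal to $1$ on
$[1,2]$. Let $V^+=V^\top(VV^\top)^{-1}$. For $y\in\R^{d_1}$ and $z\in\R^{d_2}$ of
norm at most $\varrho$, define
\[
 v^{y,z}_t=v_t+\psi_1\big(\tfrac{t-r}u\big)V^+(X_r)y+\psi_2\big(\tfrac{t-r}u\big)z .
\]
By \eqref{eq:cm}, conditionally on $\cF_r$ these shifts have Cameron--Martin norm
$O(1)$. Each of their densities therefore exceeds $\la^{-\ka}$ outside an event of
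conditional probability $O(\la^{-\infty})$. It follows that
\[
 \E[a_j(v)\mid\cF_r]\le\la^\ka\,\E[a_j(v^{y,z})\mid\cF_r]+O(\la^{-\infty}).
\]
So it is enough to bound the mean of $a_j(v^{y,z})$ over $(y,z)$, for a fixed
path $v$.

Let $\Gamma$ be the set of $(y,z)$ with $v^{y,z}\in\cB_j$. For two points of
$\Gamma$, the Alekseev--Gr\"obner formula reads
\[
 X^{y,z}_{t_j}-X^{y',z'}_{t_j}=\int_r^{t_j}\nabla\phi^{\mu;y',z'}_{t,t_j}(X_t^{y,z})\,
 V(X^{y,z}_t)\,\big(v_t^{y,z}-v_t^{y',z'}\big)\dd t .
\]
The right side is $O(u\varrho)$. By the definition of $\cB_j$, the matrix
$\nabla\phi\;V(X^{y,z}_t)V^+(X_r)$ is within $1/2$ of the identity when $\eta$ is
small and $\Lambda$ is large. If $z=z'$, the right side therefore has norm at least
$u|y-y'|/2$. Thus for each $z$, the map $y\mapsto X_{t_j}^{y,z}$ sends Lebesgue
measure on the section of $\Gamma$ to a measure of density $O(u^{-d_1})$. This
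measure is supported in a ball of radius $O(u\varrho)$ that does not depend on $z$.
On $[t_j,t_{j+1}]$ we have $v^{y,z}=v+z$, and $|v|\le2\la^\ka$ there unless
$\Gamma$ is empty. Lem.~\ref{lem:average} now gives \eqref{eq:aj}.

Summing \eqref{eq:aj}, and using $a_j\preceq\ell^2$ for the first two terms, we get
for all $m$
\[
 \E\Big[\sum_{j\ge m}a_j\Bigm|\cF_{t_{m+1}}\Big]
 \preceq\ell^2+\frac{1+\ell^{2-H}}\la\preceq\la^{-2\vartheta}.
\]
If $K$ denotes this deterministic bound, then successive conditioning gives
$\E(\sum_ja_j)^p\le p!\,K^p$ for integer $p$, as in Khasminskii's lemma. Hence
\begin{equation}\label{eq:qv}
 \Big\|\sum_ja_j\Big\|_p\preceq\la^{-2\vartheta}.
\end{equation}

\step3 Let $F_j=I_{t_{j+1}}-I_{t_j}$. We show that
$\|\E[F_j\mid\cF_{t_{j-1}}]\|_p=O(\la^{-\infty})$ for $j\ge1$. Put
$k=\psi_2((\cdot-t_{j-1})/\ell)$ and $\varrho=\ell^{H-1}$. By \eqref{eq:cm}, $v$
has the law of $v'+kz$, where $v'$ is a Gaussian process and $z$ is an independent
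centred Gaussian vector with covariance $c\varrho^2I$. The two paths agree up to
time $t_{j-1}$. The events $\{\sup|v'|>\la^\ka\}$ and $\{|z|>1/2\}$ have
probability $O(\la^{-\infty})$. We discard the first and insert a factor $\chi(z)$
for the second. For fixed $v'$ and $t\in[t_j,t_{j+1}]$, Lem.~\ref{lem:phase}
applies to the integral in $z$ on the interval $[t_{j-1},t]$, since
$\la\ell\varrho=\la^\ka$. This proves the claim.

\step4 The variables $\one_{\cB_{j-2}}(F_j-\E[F_j\mid\cF_{t_{j-1}}])$, $j\ge2$, are
martingale differences along even $j$ and along odd $j$. As the $\cB_j$ decrease,
\[
 \sum_j\one_{\cB_{j-2}}F_j^2\le\sum_ja_j+2\max_jF_j^2,\qquad
 \max_j|F_j|\lesssim\ell\sup_{[0,1]}|v| .
\]
By the inequalities of L\'epingle \cite{Lep} and Burkholder, the $L^p$ norm of the
$(2+\ka)$-variation of a martingale is bounded by a constant times that of its
square function. With \eqref{eq:qv} and Step~3, this proves \eqref{eq:var} for the
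restriction of $I$ to the points $t_j$. The variation of $I$ itself is at most a
constant times the sum of this discrete variation and $(\sum_jS_j^2)^{1/2}$. One
more use of \eqref{eq:qv} completes the proof.
\end{proof}

\section{The Flow and Path-by-Path Uniqueness}\label{sec:flow}

We now treat all $H$ together. Put $M=\lceil\beta/\ka\rceil$ and $h=h(\la)$. The
point of the next lemma is that the loss $h^{-3}$ does not grow with $M$.

\begin{lemma}\label{lem:tame}
If $\eta$ is small in terms of $M$, then
$\sup_s\|\dot\phi^\la_{s,\cdot}\|_{C^M(\cV)}\lesssim h^{-3}\la^M$ on $\cA_\la$.
\end{lemma}

\begin{proof}
Let $F,G$ be smooth maps with $\|\nabla F-I\|,\|\nabla G-I\|\le2\eta$, and put
$S=\|\nabla^{M+1}F\|+\|\nabla^{M+1}G\|$. By the Landau--Kolmogorov inequality,
their derivatives of order $j+1$ are $\lesssim\eta^{1-j/M}S^{j/M}$ for
$1\le j\le M$. Expand $\nabla^{M+1}(F\circ G)$ by Fa\`a di Bruno's formula. The two
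terms containing a derivative of order $M+1$ contribute at most
$(1+2\eta)^{M+1}S$. Every other term has at least two factors of order at least
two, and the corresponding values of $j$ sum to $M$, so it is $O(\eta S)$. For
small $\eta$ we conclude that $\|\nabla^{M+1}(F\circ G)\|\le2S$.

Let $t-s\le\tau$, and bisect $[s,t]$ repeatedly until the pieces have length at
most $h$. By \eqref{eq:boot} each generation costs a factor $4$, so
\eqref{eq:short2} gives $\|\nabla^{M+1}\phi^\la_{s,t}\|\lesssim h^{-2}\la^M$. By
interpolation,
\[
 \|\nabla^{j+1}\phi^\la_{s,t}\|\lesssim\Theta^j\quad(0\le j\le M),\qquad
 \Theta:=\la h^{-2/M}.
\]
Formula \eqref{eq:chain} has $O(1/h)$ terms, and with \eqref{eq:short2} it gives
$\|\nabla^j\dot\phi^\la_{s,t}\|\lesssim(h\la)^{-1}\Theta^j$ for $j\le M$. This
suffices if $H<1$. If $H>1$, the equation
$\partial_t\dot\phi^\la=(\nabla V^\la(\phi^\la)\dot\phi^\la+\dot V^\la(\phi^\la))v$
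bounds the total variation of $\nabla^j\dot\phi^\la_{s,\cdot}$ by
$O(h^{-1}\Theta^j)$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
\step1 We make Prop.~\ref{prop:key} uniform in $s$ and $x$. Work on $\cA_\la$ with
$\la\ge\Lambda$. If $|x|\ge2R+2$, then by \eqref{eq:boot} the trajectory stays in
the region where $V^\la$ does not depend on $\la$, so
$\dot\phi^\la_{s,\cdot}(x)=0$. By the chain rule and Lem.~\ref{lem:short},
restricting $s$ to $h\Z$ changes the supremum by $O(\la^{-1-\gamma})$. By
Lem.~\ref{lem:tame}, we may then restrict $x$ to a grid whose mesh is a fixed
negative power of $\la$, with an error of the same order. The number of remaining
pairs $(s,x)$ is polynomial in $\la$. Prop.~\ref{prop:key} with $p$ large gives
\[
 \E\Big[\one_{\cA_\la}\sup_s\|\dot\phi^\la_{s,\cdot}\|_{L^\infty(\cV)}\Big]
 \preceq\la^{-1-\delta}.
\]
Now use the interpolation inequality
$\|f\|_{\cC^\beta}\lesssim\|f\|_{L^\infty}^{1-\beta/M}\|f\|_{C^M}^{\beta/M}$ and
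Lem.~\ref{lem:tame}. Since $\beta/M\le\ka$, we obtain
$\E[\one_{\cA_\la}\cN(\la)]\preceq\la^{\beta-1-\delta}$. For small $\ka$ this is
$O(\la^{-\varepsilon})$ with some $\varepsilon>0$.

\step2 By Step~1 and Markov's inequality, the event
\[
 \Omega_\Lambda=\cG\cap\Big\{\int_\Lambda^\infty\one_{\cA_\la}\cN(\la)
 \frac{\mathrm d\la}\la\le\frac\eta3\Big\}
\]
has probability tending to $1$ as $\Lambda\to\infty$. On this event, by
\eqref{eq:start}, the continuous function $\la\mapsto\int_1^\la\cN(\nu)\dd\nu/\nu$
is at most $2\eta/3$ as long as it is at most $\eta$. Hence $\cA_\la$ holds for all
$\la$. For $t-s\le\tau$, the maps $\phi^\la_{s,t}-\mathrm{id}$ therefore converge in
$\cC^\beta$, and in the supremum norm at rate $\la^{-\beta}$, uniformly in $s,t$.
The limits of the $\phi^\la_{s,t}$ have gradient within $2\eta$ of $I$, so they are
diffeomorphisms.

Composing at most $1+1/\tau$ such maps covers all $s\le t$. The rate and the
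$\cC^\beta$ bound persist, with constants depending on $\Lambda$. Points move by at
most $1+1/\tau\le R/4$, so $\phi^\la=\Phi^\la$ on $\{|x|\le R/2\}$, and the image of
this ball under the limit map contains $\{|x|\le R/4\}$. Almost surely
$\Omega_\Lambda$ occurs for infinitely many $\Lambda$. This gives an adapted
continuous flow $\Phi$ satisfying (i), first for our $\beta$ and then along a
sequence $\beta\uparrow1+\delta$. The maps $\Phi_{s,t}$ are locally Lipschitz,
uniformly in $s$ and $t$.

\step3 By (i) with $\la=1/(t-r)$, and since $\beta>1$, the condition in
Def.~\ref{def:sol} is equivalent to $|y_t-\Phi_{r,t}(y_r)|=o(t-r)$. Flow lines are
therefore solutions. Conversely, let $y$ be a solution, fix $T\in(s,1]$ and put
$F(r)=\Phi_{r,T}(y_r)$. For $s<r<t\le T$,
\[
 |F(t)-F(r)|=|\Phi_{t,T}(y_t)-\Phi_{t,T}(\Phi_{r,t}(y_r))|=o(t-r)\qquad
 \text{as }t\downarrow r.
\]
A continuous function with zero right derivative on $(s,T)$ is constant. So
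$y_T=\Phi_{s,T}(x)$, which is (ii).

\step4 All constants above depend on $\sigma$ only through $\|\sigma\|_{\cC^\gamma}$
and the ellipticity constant. So the flows of $(\sigma_n)^\la$ converge to those of
$\sigma_n$ in probability, uniformly over large $n$. For fixed $\la$ we have
$(\sigma_n)^\la\to\sigma^\la$ in every $C^k$ norm, and the corresponding flows
converge. These two facts give the last assertion of the theorem.
\end{proof}

\section{Non-Uniqueness Below the Threshold}\label{sec:counter}

\subsection{Below $1/(2\bar H)$}

Let $m=\lfloor2/\bar H\rfloor+1$. Write $B=(Z,b^0,b^1)$ with $Z\in\R^m$, and write
points as $(z,u^0,u^1)$. Superscripts of $u$ and $b$ are read modulo $2$. We need
the following estimate, proved in App.~\ref{app}.

\begin{lemma}\label{lem:sep}
There is $c>0$ such that, for $t\in[0,2]$ and $\ell,x\in(0,1]$ with $t+\ell\ge1$,
\[
 \PP\big(\operatorname{dist}(Z[0,t],Z[t+\ell,\infty))\le x\ell^{\bar H}\big)\lesssim x^c.
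\]
\end{lemma}

\begin{proof}[Proof of Thm.~\ref{thm:sharp}(a)]
\step1 We define the coefficient. For $k\ge k_0$, with $k_0$ large, put
\[
 \rho_k=e^{-k^3},\qquad a_k=\rho_k^{1+1/(2\bar H)}e^{(4+1/\bar H)k^2}.
\]
Let $S_k$ and $S_k'$ be the shells $\{|\log|z|+k^2|\le k/4\}$ and
$\{|\log|z|+k^2|\le k/2\}$. Take $\theta\in C_c^\infty(-1,1)$ with
$\sum_{l\in\Z}\theta(\cdot-l)=1$. At level $k$, put $\theta_l(u)=\theta(u/\rho_k-l)$
and $\psi_i(z)=\prod_{n=1}^m\theta_{i_n}(z^n)$ for $i\in\Z^m$. Consider the
one-forms
\[
 \omega_\iota=\theta_l(u)\,\psi_i(z)\dd\psi_j(z),\qquad \iota=(i,j,l),
\]
where $\operatorname{supp}\psi_i$ meets $S_k$, $|i-j|_\infty\le1$ and $l\in\Z$. Let
the $\xi^k_\iota$ be independent and uniform on $[-1,1]$, with joint law $\QQ$, and
independent of $B$. Put $\omega^k=a_k\sum_\iota\xi^k_\iota\omega_\iota$. We define
$\sigma$ by the equations
\[
 \mathrm dz=\mathrm dZ,\qquad
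 \mathrm du^n=\mathrm db^n+\sum_{k\ge k_0,\ k-1\equiv n\ (\mathrm{mod}\ 2)}
 \omega^k(z,u^k)\cdot\mathrm dZ\quad(n=0,1).
\]
Thus level $k$ reads $u^k$ and acts on $u^{k-1}$, and it is supported in
$\{z\in S_k'\}$. We have $\|\omega^k\|_{\cC^\gamma}\lesssim a_k\rho_k^{-1-\gamma}$,
which is summable for $\gamma<1/(2\bar H)$. The matrix $\sigma$ is bounded and
triangular with unit diagonal, hence elliptic. It is smooth on $\{z\ne0\}$.

Let $\sigma_K$ be the smooth coefficient obtained by keeping the levels $k\le K$.
Put $\varepsilon_k=\rho_ke^{3k}$. Let $X^K$ and $\tilde X^K$ be the solutions for
$\sigma_K$ started at time $0$, the first from the origin and the second from
$\varepsilon_K$ times the unit vector in the direction $u^K$. We call
$U^n=u^n-b^n$ the \emph{offsets} of a solution.

\step2 We describe the typical behaviour of the noise. Define times by
$T_k^H=e^{-k^2}$ and $s_k^H=e^{-k^2+k}$, so that $s_{k+1}^H=e^{-k^2-k}$. Split
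$[T_k,2T_k]$ into $N_k=\lfloor(\rho_ke^{k^2+k})^{-1/\bar H}\rfloor$ equal windows.
Call a window $[t,t']$ \emph{good} if $B$ oscillates by at most $\rho_ke^{2k}$ on it
and
\[
 \operatorname{dist}(Z[0,t],Z[t',1])>2\sqrt m\,\rho_k .
\]
Let $G_k$ be the event that
\begin{itemize}
\item $Z[T_k,2T_k]\subset S_k$;
\item $|Z|<e^{-k^2-k/2}$ on $[0,s_{k+1}]$ and $|Z|>e^{-k^2+k/2}$ on $[s_k,1]$;
\item at least half of the windows are good.
\end{itemize}
An increment of $B$ over a window has size of order $\rho_ke^k$. By
self-similarity, Lem.~\ref{lem:sep} and Gaussian tail bounds, each window is good
with probability $1-O(e^{-ck})$. The same bound holds for the first two items,
using Lem.~\ref{lem:sep} with $t=0$ and $\ell=1$. By Markov's inequality,
$\PP(G_k^c)\lesssim e^{-ck}$.

On $G_k$, level $k$ acts only during $[s_{k+1},s_k]$. For $t$ in this interval, let
$c_\iota(U,t)$ be the rough integral of $\omega_\iota$ along $(Z,b^k+U)$ over
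$[s_{k+1},t]$. If no other level acts there, then $U^k$ stays constant, and
$U^{k-1}$ changes by
\[
 \Xi_k(U^k,t):=a_k\sum_\iota\xi^k_\iota\,c_\iota(U^k,t).
\]

\step3 We claim that on $G_k$, if $|U-\tilde U|\ge\varepsilon_k$, the numbers
$\Delta_\iota=c_\iota(U,s_k)-c_\iota(\tilde U,s_k)$ satisfy
\begin{equation}\label{eq:energy}
 \sum_\iota\Delta_\iota^2\gtrsim N_k\,e^{-2(m+1)k}.
\end{equation}
Fix a good window $D=[t,t']$. Let $\Psi$ be the sum of the $\psi_i$ whose support
meets $Z(D)$. Let $F$ be the sum of the $\psi_j$ whose support meets $Z[t',1]$, and
let $\Theta$ be the sum of the $\theta_l$ whose support meets $b^k(D)+U$. Then
$\Theta\Psi\dd F=\sum_{\iota\in E_D}\omega_\iota$ for a set $E_D$ of
$O(e^{2(m+1)k})$ indices.

The function $F$ equals $0$ near $Z[0,t]$ and $1$ near $Z[t',1]$. So this form
vanishes near both paths outside $D$. During $D$ it equals $\mathrm dF$ near
$(Z,b^k+U)$. It vanishes near $(Z,b^k+\tilde U)$ there, because
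$\varepsilon_k>\rho_k(e^{2k}+2)$. The chain rule for geometric rough paths gives
\[
 \sum_{\iota\in E_D}\Delta_\iota=F(Z_{t'})-F(Z_t)=1 .
\]
By the Cauchy--Schwarz inequality,
$\sum_{\iota\in E_D}\Delta_\iota^2\gtrsim e^{-2(m+1)k}$. If a good window lies
between $D$ and $D'$, then no $\operatorname{supp}\psi_i$ meets both $Z(D)$ and
$Z(D')$, so $E_D$ and $E_{D'}$ are disjoint. Summing over every second good window
proves \eqref{eq:energy}.

\step4 We show that the two solutions separate. Fix a noise path in
$\bigcap_{k\ge k_0}G_k$. The offsets at time $s_{k+1}$ depend only on the
coefficients of levels above $k$. Suppose that $|U^k-\tilde U^k|\ge\varepsilon_k$ at
that time, as is the case for $k=K$. During $[s_{k+1},s_k]$, the difference
$U^{k-1}-\tilde U^{k-1}$ changes by $a_k\sum_\iota\xi_\iota^k\Delta_\iota$. A linear
combination of independent uniform variables has density at most an absolute
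constant divided by its standard deviation \cite{Hen}. Also
$\varepsilon_{k-1}\le\rho_ke^{3k^2}$. By \eqref{eq:energy}, the conditional
$\QQ$-probability that $|U^{k-1}-\tilde U^{k-1}|<\varepsilon_{k-1}$ at time $s_k$ is
\[
 \lesssim\frac{\rho_ke^{3k^2}}{a_kN_k^{1/2}e^{-(m+1)k}}\lesssim e^{-k^2+(m+1)k}.
\]
These bounds and $\PP(G_k^c)$ are summable, and the offsets are constant after
$s_{k_0}$. So for large $k_0$ and $\varepsilon=\varepsilon_{k_0-1}$,
\begin{equation}\label{eq:apart}
 (\PP\otimes\QQ)\big(|X^K_1-\tilde X_1^K|\ge\varepsilon\big)\ge\tfrac34\qquad
 \text{for all }K\ge k_0 .
\end{equation}

\step5 We show that $\PP\otimes\QQ$-almost surely, for all large $k$,
\begin{equation}\label{eq:small}
 \sup\{|\Xi_k(U,t)|:|U|\le1,\ t\in[s_{k+1},s_k]\}\le\rho_k^{1/4}.
\end{equation}
Write $\rho=\rho_k$ and take $\alpha<\bar H$ close to $\bar H$. Split
$[s_{k+1},s_k]$ into steps of length $\rho^{1/\alpha}$, with left endpoints $r_n$.
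By \eqref{eq:good}, almost surely for large $k$, the norm $\|\B\|_\alpha$ is at most
$1$ on every step. Rescaling space by $\rho$ then shows that each step contributes
$O(1)$ to $O(1)$ of the integrals $c_\iota(U,t)$, and nothing to the others. Hence,
for all $U$ and $t$,
\[
 \sum_\iota c_\iota(U,t)^2\lesssim\#\{(n,n'):|Z_{r_n}-Z_{r_{n'}}|\le C\rho\}.
\]
By \eqref{eq:variance} below, a pair is counted with probability
$\lesssim\min\{1,(e^{Ck^2}\rho|r_n-r_{n'}|^{-\bar H})^m\}$. Since $m\bar H>1$, the
expected count is $\lesssim e^{C'k^2}\rho^{1/\bar H-2/\alpha}\lesssim
\rho^{-1/\bar H-1/2}$. Almost surely the count is therefore at most
$\rho^{-1/\bar H-1}$ for large $k$.

For such a noise path, Hoeffding's inequality gives
$\QQ(|\Xi_k(U,t)|>\rho^{1/4}/2)\le\exp(-\rho^{-1/4})$. The same division into steps
shows that $\Xi_k$ is $\alpha$-H\"older in $(U,t)$ with constant $\rho^{-C}$. A union
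bound over a grid of size polynomial in $1/\rho$, followed by the Borel--Cantelli
lemma, proves \eqref{eq:small}.

\step6 We pass to the limit. By \eqref{eq:apart} and the theorems of Fatou and
Fubini, we can fix a realisation of the coefficients with two properties. First,
\eqref{eq:small} holds $\PP$-almost surely for large $k$. Second,
$\PP(|X_1^K-\tilde X_1^K|\ge\varepsilon)\ge1/2$ for infinitely many $K$.

Almost surely $G_k$ also holds for all large $k$. For large $k$, the offsets of
$X^K$ and $\tilde X^K$ then move by at most $\sum_{j\ge k}\rho_j^{1/4}$ on $[0,s_k]$,
uniformly in $K$. On $[s_k,1]$ both paths solve the equation with the smooth
coefficient $\sigma_{K\wedge(k-1)}$. So the family is almost surely equicontinuous,
and its laws are tight. Along a subsequence of the above values of $K$, the triple
$(W,X^K,\tilde X^K)$ converges in law to some $(W,X,\tilde X)$. We have
$X_0=\tilde X_0=0$ and $\PP(|X_1-\tilde X_1|\ge\varepsilon)\ge1/2$.

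The increments of $W$ after time $t$ are independent of the triple up to time $t$,
and this passes to the limit. So $W$ is a Brownian motion, and $B$ an fBm, for the
filtration of $(W,X,\tilde X)$. As the law of $W$ does not depend on $K$, the
convergence extends to bounded test functions that are measurable in $W$ and
continuous in the other variables. On the event
$\{\inf_{[s_k,1]}|Z|>e^{-k^2+k/2}\}$, the paths $X^K$ and $\tilde X^K$ with $K\ge k$
follow the flow of $\sigma_{k-1}$ on $[s_k,1]$. For fixed $W$ this is a closed
condition, so it holds for $X$ and $\tilde X$. Almost surely this event occurs for
all large $k$, and on it $\sigma=\sigma_{k-1}$ near both paths during $[s_k,1]$.

Thus $X$ and $\tilde X$ are classical solutions on every $[r,1]$ with $r>0$. By
Lem.~\ref{lem:consistent}(b) they satisfy Def.~\ref{def:sol}. If $H>1/2$, then
$\sigma\in\cC^\gamma$ for some $\gamma\in(1/\bar H-1,1)$. In that case
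\eqref{eq:euler0} holds for the $\sigma_k$ uniformly in $k$, and so both paths are
classical solutions on $[0,1]$.
\end{proof}

\subsection{Below $1-1/H$}

\begin{proof}[Proof of Thm.~\ref{thm:sharp}(b)]
Let $n=\lfloor H\rfloor$ and $s=1/2$, and write $B=(Z,b)$ with $Z\in\R^n$. With
$f(y)=\operatorname{sgn}(y)(|y|\wedge1)^\gamma$, consider
\[
 \mathrm dz=\mathrm dZ,\qquad
 \mathrm du=\mathrm db+e^{-|z|^2}f\big(u-\tfrac12|z|^2\big)\dd Z^1 .
\]
The coefficient is elliptic and belongs to $\cC^\gamma$. Start at time $s$ from
$x=(p,\frac12|p|^2)$. Then $Y=u-\frac12|z|^2$ solves
\begin{equation}\label{eq:peano}
 \partial_tY=\partial_tq+c_tf(Y),\qquad Y_s=0,
\end{equation}
where $c_t=e^{-|z_t|^2}\partial_tZ^1_t$ and
\[
 q_t=b_t-b_s-p\cdot(Z_t-Z_s)-\tfrac12|Z_t-Z_s|^2 .
\]
The Gaussian vector $(\partial_t^kZ^1_s)_{1\le k\le n}$ is non-degenerate, since by
\eqref{eq:cm} Cameron--Martin shifts move it in every direction. The components of
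$Z$ are independent, so the vectors $\partial^k_tZ_s$, $1\le k\le n$, almost surely
form a basis of $\R^n$. We can therefore choose an $\cF_s$-measurable $p$ such that
$\partial_t^kq_s=0$ for $1\le k\le n$.

Take $1/(1-\gamma)<\theta<H'<H$ with $H'>n$. Since $q\in\cC^{H'}$, we have
$|\partial_tq_t|\le C(t-s)^{H'-1}$ with a random constant. With probability $1/2$
we have $c_s>0$. Since $\theta\gamma<\theta-1<H'-1$, on this event $(t-s)^\theta$ is
a subsolution and $-(t-s)^\theta$ is a supersolution of \eqref{eq:peano} for small
$t-s$. The maximal solution of \eqref{eq:peano} lies above the first and the minimal
solution lies below the second, so they differ.
\end{proof}

\appendix
\section{A Gaussian Separation Estimate}\label{app}

For each component of $Z$ and $0\le r<r'$,
\begin{equation}\label{eq:variance}
 \|Z_{r'}-Z_r\|_2\asymp(r')^{H-\bar H}(r'-r)^{\bar H}.
\end{equation}
For $H<1$ this is an equality. For $H>1$, integrate the covariance of $\partial_tZ$
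over $[r,r']^2$. This covariance is non-negative and $\lesssim(r')^{2H-2}$, and it is
$\gtrsim(r')^{2H-2}$ on $[r'/2,r']^2$.

\begin{proof}[Proof of Lem.~\ref{lem:sep}]
For $u=2^n\ell$ with $n\ge0$, consider the pairs $r\le t$, $r'\ge t+\ell$ with
$u\le r'-r\le2u$. They lie in $I=[(t-2u)_+,t+2u]$. Put
$D=u^{\bar H}(1+u)^{H-\bar H}$. By \eqref{eq:variance}, each component of
$Z_{r'}-Z_r$ has standard deviation $\gtrsim D$. Increments over subintervals of $I$
of length $\varepsilon u$ have standard deviation $\lesssim\varepsilon^{\bar H}D$.

Fix $a\in(2/m,\bar H)$, and for $y\in(0,1]$ cover $I$ by cells of length $y^{1/a}u$.
By Kolmogorov's criterion, outside an event of probability $O(y)$ the oscillation of
$Z$ on every cell is at most $yD$. Choose one of the above pairs in each product of
two cells that contains such a pair. A union bound shows that
$|Z_{r'}-Z_r|\le yD$ for some pair with probability $\lesssim y+y^{m-2/a}$. Take
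$y=x2^{-n\bar H}$, so that $x\ell^{\bar H}\le yD$, and sum over $n$.
\end{proof}

\end{document}
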